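# The optimal constant for sums of linear transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L_1,\dots,L_k$ be irreducible, coprime integer matrices. We prove that the least size of $L_1A+\dots+L_kA$ over $n$-element sets $A$ is $(h+o(1))n$, where $h$ is the optimal constant in the same problem for Lebesgue measure. The matrices need not commute and may all be singular. We also prove an explicit lower bound for $h$. It is strictly larger than the constant in the Bukh–Conlon–Lim conjecture, recently proved by Yan, unless the matrices are simultaneously conformal.

## 1. Introduction

Let $L=(L_1,\dots,L_k)$ be a family of $d\times d$ matrices over a field $F$, and write
$$L(A)=L_1A+\dots+L_kA .$$
The family is *irreducible* if at least two $L_i$ are nonzero and $\dim L(U)>\dim U$ for every subspace $0\ne U\ne F^d$. The first condition only excludes a trivial case with $d=1$. For integer families we take $F=\mathbb Q$. An integer family is *coprime* if $|\det P\det Q|\ge1$ whenever $P,Q\in GL_d(\mathbb Q)$ and $PLQ=(PL_iQ)_i$ is integral. For a real family put
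$$c(L)=\Big(\sum_i|\det L_i|^{1/d}\Big)^d .$$

### Previous results

Revising a conjecture of Bukh, Conlon and Lim [CL1] conjectured that $|L(A)|\ge c(L)|A|-o(|A|)$ for irreducible coprime $L$. They proved this for $k=2$.

Lopez Bruch, Jing and Mudgal [LJM] proved $|L(A)|\ge k^d|A|-O(|A|^{1-\delta})$ for irreducible families of invertible matrices over $\mathbb Q$ or $\mathbb R$. They obtained the constant $c(L)$ when $L$ splits into irreducible coprime pairs.

Yan [Y] has since proved the full conjecture, in the form
$$|L(A)|\ge c(L)|A|-O(|A|^{1-1/d}).$$

The constant $c(L)$ need not be optimal. Extending work of Krachun and Petrov [KP], Conlon and Lim [CL2] found the optimal constant, with error $o(|A|)$, for sums of algebraic dilates and for *pre-commuting* families. These are the families for which the $PL_i$ commute for some invertible $P$. To my knowledge, the optimal constant for general families was not known.

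### New results

For a real family define
$$h(L)=\inf\Big\{\frac{\operatorname{vol}L(E)}{\operatorname{vol}E}:\ E\subset\mathbb R^d\text{ compact},\ \operatorname{vol}E>0\Big\}.$$

**Theorem 1.** *Let $L$ be an irreducible coprime integer family. Every $A\subset\mathbb R^d$ of size $n\ge3$ satisfies*
$$|L(A)|\ge h(L)\,n-O_L\Big(n\Big(\frac{\log\log n}{\log n}\Big)^{1/d}\Big).$$
*If some $L_i$ is invertible, the error is $O_L(n/\log n)$. The constant is optimal for every such family: there are $n$-element sets $A\subset\mathbb Z^d$ with $|L(A)|=(h(L)+o(1))n$.*

Let $\|M\|_1$ be the sum of the singular values of $M$, and put
$$\tau(L)=\inf_{P,Q\in SL_d(\mathbb R)}\Big(\frac1d\sum_i\|PL_iQ\|_1\Big)^d .$$
Call $L$ *conformal* if, for some $P,Q\in GL_d(\mathbb R)$, each $PL_iQ$ is a scalar multiple of an orthogonal matrix.

**Theorem 2.**

(a) *Every real family satisfies $h(L)\ge\tau(L)\ge c(L)$.*

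(b) *If $L$ is rational, irreducible over $\mathbb Q$ and not conformal, then $\tau(L)>c(L)$.*

(c) *Suppose $L$ is rational and irreducible, and each $L_i$ has at most one nonzero entry in each row and each column. Put $G_{ab}=\sum_i|(L_i)_{ab}|$. Then*
$$h(L)=\min_{x\in(0,\infty)^d}\ \prod_{a=1}^d\frac{(Gx)_a}{x_a}.$$

Thus Theorem 1 strictly improves the main term in [Y] for every non-conformal family. For conformal families an ellipsoid shows that $h(L)=c(L)$, so the main term cannot be improved.

The next result extends Theorem 1 to all families considered in [LJM], including the real ones.

**Theorem 3.** *Let $L$ be irreducible over a field $F$ of characteristic zero. Call a nonzero finite-dimensional $\mathbb Q$-subspace $U\subset F^d$ tight if $\dim_{\mathbb Q}L(U)=\dim_{\mathbb Q}U$.*

*If there is no tight subspace, then $|L(A)|/|A|\to\infty$ as $|A|\to\infty$.*

*Otherwise let $U$ be a minimal tight subspace, of dimension $e$. In suitable bases the maps $L_i:U\to L(U)$ form an irreducible coprime integer family $L'$, and for every $n$*
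$$\min_{A\subset F^d,\ |A|=n}|L(A)|=\min_{A\subset\mathbb Z^e,\ |A|=n}|L'(A)| .$$

**Examples.**

1. Take $L_1=I$, $L_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}$ and $L_3=\begin{pmatrix}q&0\\0&1\end{pmatrix}$, with an integer $q\ge2$. This family is not pre-commuting. The constants in [LJM] and [Y] are $9$ and $(2+\sqrt q)^2$. By Theorems 1 and 2(c), the optimal constant is $(1+\sqrt{2q+2})^2$.

2. Take $d=k=3$ and $L_ix=e_i\times x$. Over any field, $L$ maps the line through $u$ to the plane $u^\perp$. So $L$ is irreducible over $\mathbb Q$ and modulo every prime, which suffices for our proof (see §3). Here $c(L)=0$, and the optimal constant is $8$. As I recall, this example and the conjectured value $8$ are proposed in the concluding remarks of [CL2].

3. For algebraic $\lambda_1,\dots,\lambda_k$, let $H$ be the optimal constant found in [CL2]. Theorems 1 and 3 give
$$|A+\lambda_1A+\dots+\lambda_kA|\ge H|A|-O(|A|/\log|A|)\qquad(A\subset\mathbb C).$$

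I do not obtain a closed formula for $h(L)$ in general, or a power-saving error. In particular, for conformal families Yan's theorem remains stronger.

### Method

Section 2 proves a triangular form of Hall's theorem for linear maps. Section 3 uses it to prove the desired inequality with $L(A)$ thickened by a fixed box, dilated by an arbitrary factor. Section 4 shows that we may assume $A$ absorbs a long box, and §5 uses this to remove the thickening. Theorem 2 is proved in §6.

The idea of comparing with the continuous problem through local densities comes from [KP]. Our threshold operators are relatives of compressions and of the lattice densities of [CL2].

Throughout, $B(n)=\{-n,\dots,n\}^d$.

## 2. A triangular form of Hall's theorem

A family satisfies *Hall's condition* if $\dim L(U)\ge\dim U$ for all subspaces $U$.

**Lemma 4.** *Suppose $L$ satisfies Hall's condition over a field $F$. Then there are a basis $v_1,\dots,v_d$, a permutation $\pi$ of $[d]$ and indices $i_1,\dots,i_d$ such that the vectors $w_l=L_{i_l}v_{\pi(l)}$ form a basis and*
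$$L_{i_l}v_j\in W_{l-1}\quad\text{for all }j<\pi(l),\qquad\text{where }W_l=\operatorname{span}(w_1,\dots,w_l).$$

The regrading step below is the dual update of the Hungarian method; compare [HIOS]. The reduction to forests is suggested by torus localisation for quivers [W].

*Proof.* We prove a more general statement. A *network* is a finite bipartite multigraph, with edges directed from sources to sinks. It carries a nonzero space $V_x$ at each vertex and a nonzero linear map $L_e:V_s\to V_t$ on each edge $e:s\to t$. The sources have total dimension $d$, and so do the sinks.

A network is *Hall* if, for all choices of subspaces $U_s\subset V_s$ at the sources,
$$\sum_t\dim\sum_{e:s\to t}L_eU_s\ \ge\ \sum_s\dim U_s .$$

A *matching* consists of an ordered basis of each $V_x$ and a bijection $v\mapsto v'$ from source basis vectors to sink basis vectors, with the following property. For each $v$ there is an edge $e$, from the vertex of $v$ to the vertex of $v'$, such that the span of the vectors preceding $v'$ contains $L_ev-v'$ and contains $L_eu$ for every $u$ preceding $v$.

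We claim that every Hall network has a matching. The lemma is the case of one source and one sink.

*Graded networks.* Give the edges integer costs $c_e$. A grading $V_x=\bigoplus_{a\in\mathbb Z}V_x^a$ of all the spaces is *admissible* if
$$L_eV_s^a\subset\bigoplus_{b\le a+c_e}V_t^b\qquad\text{for all }e:s\to t\text{ and all }a.$$
The *graded network* has the nonzero pieces $V_x^a$ as vertices and the nonzero components $V_s^a\to V_t^{a+c_e}$ of the $L_e$ as edges. A matching of the graded network gives a matching of the original network: at each vertex, concatenate the bases in order of increasing degree.

The *weight* of a grading is
$$\sum_{t,b}b\dim V_t^b-\sum_{s,a}a\dim V_s^a .$$
Admissible gradings exist: give the sources degree $0$ and the sinks degree $\min c_e$. Suppose the network is Hall, and let $c=\max c_e$. Then for each $a$, the sink pieces of degree at most $a+c$ have at least the total dimension of the source pieces of degree at most $a$. So the weight is at most $cd$, and there is an admissible grading of maximum weight.

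For any such grading, the graded network is Hall. Otherwise take subspaces $U_s^a\subset V_s^a$ whose images in the graded network span spaces $Z_t^b\subset V_t^b$ of smaller total dimension. Lower the degrees of all $U_s^a$ and $Z_t^b$ by one, and let chosen complements keep their degrees. The new grading is admissible and has larger weight, a contradiction.

*Induction.* Call a network *simpler* than another if it has more vertices, or equally many vertices and fewer edges. There are at most $2d$ vertices, so we may induct on this relation.

A Hall network has no isolated vertices. If every component is a single edge, all the maps are isomorphisms and a matching exists. In every other case we find a maximum-weight grading whose graded network is simpler.

If there is a cycle, possibly of length two, give one of its edges cost $1$ and all other edges cost $0$. Take a maximum-weight grading. If no vertex splits, the equations $\deg t=\deg s+c_e$ cannot all hold around the cycle, so an edge disappears.

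Otherwise the graph is a forest, and some leaf has a neighbour of degree at least two. Let $e:s\to t$ be the edge at that leaf. Take all costs zero, so that any admissible grading of weight $0$ has maximum weight.

- If the leaf is $s$, then $L_e$ is injective. Give $V_s$ and $L_eV_s$ degree $0$. Give a complement of $L_eV_s$ in $V_t$, and all other spaces, degree $1$.
- If the leaf is $t$, then $L_e$ is surjective. Give $V_t$ and a complement of $\ker L_e$ degree $1$. Give $\ker L_e$, and all other spaces, degree $0$.

In both cases the grading is admissible and has weight $0$. The neighbour of the leaf either splits or loses its other edges. ∎

**The schedule.** Given the data in Lemma 4, define the *level* of $(i,j)\in[k]\times[d]$ as the least $l\ge0$ with $L_iv_1,\dots,L_iv_j\in W_l$. The pair $(i_l,\pi(l))$ has level $l$, and $(i_l,j)$ has smaller level for $j<\pi(l)$. Call $(i_l,\pi(l))$ the $l$-th *pivot*, and call all other pairs *idle*.

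List the pairs by increasing level. Within a level, put the pivot first (level $0$ has none), and then the other pairs by increasing $j$. This list, the *schedule*, has two properties.

- For each $i$, the pairs $(i,1),\dots,(i,d)$ occur in this order.
- If an idle pair $(i,j)$ is preceded by exactly $l$ pivots, then $L_iv_j\in W_l$.

## 3. A thickened inequality

For a nonempty finite subset $P$ of an abelian group and $t\in(0,1]$, define
$$\Theta_{P,t}E=\{x:\ |(x+P)\cap E|\ge t|P|\}.$$
The following properties follow directly from the definition.

- **(T1)** $\Theta_{P,t}E\subset E-P$. The operator is increasing in $E$, decreasing in $t$, and commutes with translations.
- **(T2)** $\int_0^1\mu(\Theta_{P,t}E)\,dt=\mu(E)$ for any translation-invariant measure $\mu$.
- **(T3)** If a homomorphism $M$ is injective on $P$ and $ME+Z\subset Y$, then $M\Theta_{P,t}E+Z\subset\Theta_{MP,t}Y$.
- **(T4)** If $|P\setminus(P+z)|\le\varepsilon|P|$ and $t>\varepsilon$, then $\Theta_{P,t}E+z\subset\Theta_{P,t-\varepsilon}E$.

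Let $L$ be a coprime integer family and put $h=h(L)$. Then $L$ satisfies Hall's condition modulo every prime $p$. Indeed, for a subspace $U\subset\mathbb F_p^d$, write the preimages of $U$ and $L(U)$ in $\mathbb Z^d$ as $Q\mathbb Z^d$ and $P^{-1}\mathbb Z^d$. Then $PLQ$ is integral, so
$$1\le|\det P\det Q|=p^{\dim L(U)-\dim U}.$$
This is our only use of coprimality.

Fix a positive integer $b$ with $L([0,1]^d)\subset[-b,b]^d$.

**Proposition 5.** *For every finite $X\subset\mathbb Q^d$ and every rational $q>0$,*
$$|L(X)+qB(b)|\ge h|X|,$$
*where $qB(b)$ is the dilate of $B(b)$ by $q$.*

*Proof.* After scaling, $X\subset\mathbb Z^d$ and $q$ is an integer. Let $\Gamma_q=\mathbb R^d\times(\mathbb Z/q\mathbb Z)^d$, with $L_i$ acting on both factors. Let $\mu_q$ be the product of Lebesgue measure and the uniform probability measure. We claim that
$$\mu_q(L(E))\ge h\,\mu_q(E)\qquad\text{for all compact }E\subset\Gamma_q.\tag{1}$$

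For $q=1$ this is the definition of $h$. For $q>1$, choose a prime $p\mid q$ and assume (1) for $q/p$. Identify the kernel of $\Gamma_q\to\Gamma_{q/p}$ with $\mathbb F_p^d$. On it, $L$ acts by its reduction modulo $p$, so Lemma 4 applies. For $t\in(0,1]^d$ define compact sets by $E_t^0=E$, $Y_t^0=L(E)$ and
$$E_t^j=\Theta_{\mathbb F_pv_j,\,t_j}E_t^{j-1},\qquad Y_t^l=\Theta_{\mathbb F_pw_l,\,t_{\pi(l)}}Y_t^{l-1}.$$
Then $E_t^j$ is invariant under translation by $v_1,\dots,v_j$, and $Y_t^l$ under translation by $W_l$.

Consider an initial segment of the schedule containing $l$ pivots and, for each $i$, exactly $n_i$ pairs with first entry $i$. By induction along the schedule,
$$\sum_iL_iE_t^{n_i}\subset Y_t^l .$$
At a pivot this follows from (T3). At an idle pair $(i,j)$ it follows from $E_t^j\subset E_t^{j-1}+\mathbb F_pv_j$ and $L_iv_j\in W_l$.

At the end we have $L(E_t^d)\subset Y_t^d$. Both $E_t^d$ and $Y_t^d$ are invariant under $\mathbb F_p^d$, so they descend to $\Gamma_{q/p}$ with the same measures. Hence $\mu_q(Y_t^d)\ge h\mu_q(E_t^d)$. Integrating over $t$ and using (T2) proves (1).

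For finite $X\subset\mathbb Z^d$ put
$$X^*=\bigcup_{x\in X}(x+[0,q]^d)\times\{x\bmod q\}.$$
Each cell has measure $1$, and distinct cells meet in null sets. So $\mu_q(X^*)=|X|$. Since $L(X^*)\subset(L(X)+qB(b))^*$, the proposition follows from (1). ∎

## 4. Sets with a small sum

In this section $L$ is irreducible over a field $F$ of characteristic zero, and $A\subset F^d$ is finite with
$$|A|\ge2,\qquad|L(A)|\le K|A| .$$
Implied constants depend on $L$ and $K$. We use three standard facts [TV, Corollary 6.29, Lemma 2.14, Theorem 5.33].

- *Plünnecke–Ruzsa.* If $|S+S|\le C|S|$, the iterated sumsets satisfy $|nS-n'S|\le C^{n+n'}|S|$.
- *Ruzsa covering.* If $|A+Z|\le C|A|$, then $Z$ is covered by at most $C$ translates of $A-A$.
- *Freiman.* In a torsion-free group, a set with $|A+A|\le C|A|$ lies in a proper progression of rank $O_C(1)$ and size $O_C(|A|)$.

Since all the $L_i$ may be singular, it is not immediate that $A$ has small doubling. We begin with the observation that
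$$\sum_{j\ne i}L_jF^d=F^d\qquad\text{for every }i.\tag{2}$$
This is clear for $d=1$. If $d\ge2$ and the left side lay in a hyperplane $Z$, then a hyperplane $U\subset L_i^{-1}Z$ would satisfy $L(U)\subset Z$, contradicting irreducibility. In particular, $L$ satisfies Hall's condition.

**Lemma 6.** *Put $S=L(A)$. Then $|S|\ge|A|$ and $|S+S|\ll|A|$. Moreover, $|\sum_{j\ne i}L_jA|\ge K^{-d}|A|$ for every $i$.*

*Proof.* Let $\mathbf H$ and $\mathbf I$ denote entropy and mutual information. Let $X,X_1,\dots,X_k$ be independent and uniform on $A$. For a subspace $U$ put $g(U)=\mathbf H(X\mid X\bmod U)$. This function is nondecreasing and takes finitely many values.

Build a chain $0=U_0\subsetneq\dots\subsetneq U_r=F^d$, in the manner of Harder and Narasimhan, by choosing $U_a$ to maximise
$$\mu_a=\frac{g(U_a)-g(U_{a-1})}{\dim U_a-\dim U_{a-1}} .$$
Maximality gives $\mu_1\ge\dots\ge\mu_r\ge0$ and $d\mu_1\ge\log|A|$. It also gives
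$$g(U_a)-g(U)\ge\mu_a\dim(U_a/U)\qquad\text{whenever }U_{a-1}\subset U\subset U_a.$$

For $I\subset[k]$ put $Y_I=\sum_{i\in I}L_iX_i$ and $L_I(U)=\sum_{i\in I}L_iU$. We claim that
$$\mathbf H(Y_I)\ge\sum_a\mu_a\big(\dim L_I(U_a)-\dim L_I(U_{a-1})\big).\tag{3}$$
Add the spaces $L_iU_a$, $i\in I$, one at a time, in order of increasing $a$. Consider a step from $Z'$ to $Z=Z'+L_iU_a$, and put $U=U_a\cap L_i^{-1}Z'\supset U_{a-1}$. Condition on $X_i\bmod U_a$ and on all the other $X_j$. These data determine $Y_I\bmod Z$. Given them, $Y_I\bmod Z'$ determines $X_i\bmod U$. Therefore
$$\mathbf H(Y_I\bmod Z'\mid Y_I\bmod Z)\ge g(U_a)-g(U)\ge\mu_a\dim(Z/Z').$$
The chain rule gives (3).

Put $Y=Y_{[k]}$. Irreducibility gives $\dim L(U_a)\ge\dim U_a+1$ for $0<a<r$. Summation by parts in (3) then yields
$$\log|S|\ge\mathbf H(Y)\ge\log|A|+\mu_1-\mu_r .$$
So $|S|\ge|A|$ and $\mu_1-\mu_r\le\log K$. For $I=[k]\setminus\{i\}$, (2) and (3) now give
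$$\mathbf H(Y_I)\ge d\mu_r\ge\log|A|-d\log K .$$
This proves the last assertion.

It also shows that every independent random variable $Z$ with values in $L_iA$ satisfies
$$\mathbf H(Y_I+Z)-\mathbf H(Y_I)\le\kappa:=(d+1)\log K,$$
because $Y_I+Z\in S$. The left side equals $\mathbf I(Z;Y_I+Z)$. By data processing, the bound persists when $Y_I$ is replaced by $Y$, or by $Y$ plus any further independent variable.

Let $Y^1,\dots,Y^{2k}$ be independent copies of $Y$. Adding their summands one at a time gives
$$\mathbf H\Big(\sum_jY^j\Big)\le\mathbf H(Y)+2k^2\kappa .$$
Independently of these copies, choose a uniform element of $S+S$. Write it as $Z^1+\dots+Z^{2k}$, where each $Z^j$ takes values in a fixed one of the sets $L_iA$. The $Z^j$ may depend on one another. Then
$$\begin{aligned}\log|S+S|&\le\mathbf H\Big(\sum_j(Y^j+Z^j)\Big)\\&\le\mathbf H\Big(\sum_jY^j\Big)+\mathbf I\big((Z^j)_j;(Y^j+Z^j)_j\big)\\&\le\mathbf H\Big(\sum_jY^j\Big)+\sum_j\big(\mathbf H(Y^j+Z^j)-\mathbf H(Y^j)\big)\\&\le\log|A|+O(1).\qquad∎\end{aligned}$$

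We next use the standard characterisation of full noncommutative rank ([FR]; see [GGOW, Theorem 1.4]). Over an infinite field, Hall's condition implies that
$$T=\sum_iC_i\otimes L_i$$
is invertible for some $m$ and some $m\times m$ matrices $C_i$. Since $\det T$ is a polynomial in their entries, we may take the $C_i$ integral.

Fix such a $T$, and let $N_{ab}$ be the $d\times d$ blocks of $T^{-1}$. Let $\mathcal O$ be the ring generated by $I$ and all the $N_{ab}L_i$. It has two useful properties.

**(R1)** Let $U\subset F^d$ be a finite-dimensional subspace over $\mathbb Q$ or over $F$. Over that field, $\dim L(U)\ge\dim U$, with equality exactly when $U$ is $\mathcal O$-invariant.

Indeed, $T(U^m)\subset L(U)^m$, and equality holds exactly when $T^{-1}(L(U)^m)\subset U^m$.

**(R2)** If an additive map $\phi:F^d\to F^d$ commutes with $\mathcal O$, then $|L(\phi X)|\le|L(X)|$ for every finite $X$.

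Indeed, $\sum_iL_ix_i=0$ holds exactly when $\sum_iN_{ab}L_ix_i=0$ for all $a,b$, and $\phi$ preserves these equations.

Call a set *controlled* if it is covered by $O(1)$ translates of $A-A$. The next two lemmas have analogues in [CL2] and [Y, §3] for families with an invertible member.

**Lemma 7.** *Sums and differences of two controlled sets are controlled, and each fixed element of $\mathcal O$ maps controlled sets to controlled sets. Every controlled $Z$ satisfies $|A+Z|\ll|A|$. Finally, for some $\gamma=\gamma(L,K)>0$, there are $u\ne0$ and $N\ge|A|^\gamma$ such that $\{-N,\dots,N\}u$ is controlled.*

*Proof.* Translate so that $0\in A$. Then $L_iA\subset S$, so $T(A^m)\subset(nS-nS)^m$ for a fixed $n$. By Lemma 6 and Plünnecke–Ruzsa,
$$|A+A|^m=|T(A^m)+T(A^m)|\ll|A|^m$$
and
$$|A^m+T^{-1}(S^m)|=|T(A^m)+S^m|\ll|A|^m .$$
The projection of $A^m+T^{-1}(S^m)$ to the $a$-th factor contains $A+N_{ab}S$, and its nonempty fibres have at least $|A|^{m-1}$ points. Hence $|A+N_{ab}L_iA|\ll|A|$.

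By Plünnecke–Ruzsa and Ruzsa covering, $2A-2A$ and all the sets $N_{ab}L_iA$ are controlled, and $|A+A-A|\ll|A|$. This gives the statements about sums, differences and $|A+Z|$. It follows that each $N_{ab}L_i(A-A)$ is controlled. So the generators of $\mathcal O$ preserve controlled sets, and hence so does each fixed element of $\mathcal O$.

Finally, take the progression containing $A$ given by Freiman's theorem. Let $N$ be its longest side length and $u$ the corresponding step. Then $N\ge|A|^\gamma$, and $A+\{-N,\dots,N\}u$ lies in three translates of the progression. Apply Ruzsa covering. ∎

**Lemma 8.** *If $F=\mathbb Q$, there is $A'\subset\mathbb Q^d$ with*
$$|A'|=|A|,\qquad|L(A')|\le|L(A)|,\qquad|A'+B(N)|\ll|A|,$$
*where $N\ge|A|^\gamma$.*

*Proof.* By (R1), $\mathbb Q^d$ is a simple module over the algebra $\mathbb Q\mathcal O$. Its commutant $\Delta$ is therefore a division algebra. Fix a $\Delta$-basis $f_1,\dots,f_s$ of $\mathbb Q^d$, and let $e_1,\dots,e_d$ be the standard basis. By the Jacobson density theorem, there are a fixed integer $\nu\ge1$ and fixed $M_{aj}\in\mathcal O$ with
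$$M_{aj}f_a=\nu e_j,\qquad M_{aj}f_{a'}=0\quad(a'\ne a).$$

Take $u$ and $N$ from Lemma 7. Write $u=\sum_a\theta_af_a$ with $\theta_a\in\Delta$, choose $a$ with $\theta_a\ne0$, and put $\theta=\nu\theta_a$. Then $M_{aj}u=\theta e_j$, so
$$\theta B(N)=\sum_jM_{aj}\big(\{-N,\dots,N\}u\big)$$
is controlled. Take $A'=\theta^{-1}A$ and use (R2). ∎

## 5. Proofs of Theorems 1 and 3

Let $L$ be as in Theorem 1 and put $h=h(L)$. Apply to each coordinate a $\mathbb Q$-linear map $\mathbb R\to\mathbb Q$ that is injective on the coordinates occurring in $A$. This preserves $|A|$ and does not increase $|L(A)|$. So we may assume $A\subset\mathbb Q^d$.

We may also assume that $|A|$ is large and $|L(A)|\le h|A|$. By Lemma 8 we may then assume
$$|A+B(N)|\ll|A|,\qquad N\ge|A|^\gamma.\tag{4}$$

### 5.1. When some matrix is invertible

Suppose $L_1$ is invertible, and put $Y=\sum_{i\ge2}L_iA$. Choose a nonempty $X\subset A$ minimising $\rho=|L_1X+Y|/|X|$. Then $\rho\le|L(A)|/|A|\le h$. By Lemma 6,
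$$|X|\ge|Y|/\rho\gg|A|.$$

Petridis's lemma [P, Proposition 2.1] says that if $Z$ minimises $|Z'+Y|/|Z'|$ among its nonempty subsets $Z'$, with minimum $\rho$, then $|Z+Y+C|\le\rho|Z+C|$ for all finite $C$. Taking $Z=L_1X$ gives
$$|L_1X+Y+L_1C|\le\rho\,|X+C|\qquad\text{for all finite }C.\tag{5}$$

Put $D=|\det L_1|$. Since $DL_1^{-1}$ is integral, there is a fixed integer $R\ge2$ with
$$DL_1^{-1}\big(L(B(n))+B(b)\big)\subset B(Rn)\qquad\text{for all }n\ge1.$$
Let $J=\lfloor\log N/\log R\rfloor$, and put $P_s=D^{J-s}B(R^s)$ for $0\le s\le J$. For $s<J$ we have $L(P_s)+D^{J-s}B(b)\subset L_1P_{s+1}$. Proposition 5 and (5) give
$$h|X+P_s|\le|L(X+P_s)+D^{J-s}B(b)|\le|L_1X+Y+L_1P_{s+1}|\le\rho|X+P_{s+1}|.$$
Multiplying these inequalities,
$$(h/\rho)^J\le|A+B(N)|/|X|\ll1 .$$
Hence $|L(A)|/|A|\ge\rho\ge h-O(1/J)$. Since $J\gg\log|A|$, this is the required bound.

### 5.2. The general case

We repeat the proof of Proposition 5 with progressions in place of subgroups. Apply Lemma 4 over $\mathbb Q$, scaling so that $v_j\in\mathbb Z^d$. Put $D=|\det(w_1,\dots,w_d)|$, so that $D\mathbb Z^d\subset\sum_l\mathbb Zw_l$. Set
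$$R=\lceil\log N\rceil,\qquad r=\Big\lfloor\Big(\frac{\log N}{2\log R}\Big)^{1/d}\Big\rfloor,\qquad J=r^d,$$
and
$$I_s=D^s\{-R^{J-s},\dots,R^{J-s}\}\qquad(0\le s\le J).$$
As $N$ is large, $R\ge D$, so $I_0\supset I_1\supset\dots\supset I_J$. Also $R^J\le\sqrt N$, so $\sum_jI_0v_j\subset B(N)$. Unless stated otherwise, integrals are over $t\in(0,1]^d$.

**The source sets.** We choose nested integer intervals
$$[0,J]=[\alpha_0,\beta_0]\supset\dots\supset[\alpha_d,\beta_d],\qquad\beta_j-\alpha_j=r^{d-j},$$
independent of $t$. At the same time we define $E_t^0=A$ and
$$E_t^j=\big(\Theta_{I_{\alpha_j}v_j,\,t_j}E_t^{j-1}\big)\cap\big(E_t^{j-1}+I_{\beta_j}v_j\big).$$

Suppose the choices up to $j-1$ have been made. By (T1), each set $E_t^{j-1}+I_sv_j$ lies in $A+B(N)$. So the function
$$s\mapsto\int|E_t^{j-1}+I_sv_j|\,dt$$
is nonincreasing and, by (4), is $O(|A|)$. Divide $[\alpha_{j-1},\beta_{j-1}]$ into $r$ equal intervals. Let $[\alpha_j,\beta_j]$ be one over which this function drops by $O(|A|/r)$.

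By (T1) and (T2), $\int|E_t^j|\,dt\ge\int|E_t^{j-1}|\,dt-O(|A|/r)$. Therefore
$$\int|E_t^d|\,dt\ge|A|-O(|A|/r),\qquad|E_t^d|\ll|A|\ \text{ for all }t.\tag{6}$$

**The target sets.** Define $Y_t^0=L(A)$ and
$$Y_t^l=\Theta_{I_{\alpha_{\pi(l)}}w_l,\ t_{\pi(l)}}Y_t^{l-1}.$$
By (T2), $\int|Y_t^d|\,dt=|L(A)|$.

Put $\sigma=\alpha_d$, so that $\alpha_j\le\sigma<\beta_j$ for all $j$. Let
$$Z_l=\Big\{\sum_{a\le l}D^\sigma z_aw_a:\ z_a\in\mathbb Z,\ |z_a|\le CR^{J-\sigma-1}\Big\}.$$
For a sufficiently large constant $C=C(L)$, the choice of $D$ gives
$$I_{\beta_j}L_iv_j\subset I_{\sigma+1}L_iv_j\subset Z_l\ \text{ whenever }L_iv_j\in W_l,\qquad D^{\sigma+1}B(b)\subset Z_d.\tag{7}$$

Put $\varepsilon=C/R$. For $\alpha\le\sigma$, each coefficient $D^\sigma z_a$ is a multiple of the step $D^\alpha$ of $I_\alpha$. The number of steps is at most
$$CD^{\sigma-\alpha}R^{J-\sigma-1}\le\varepsilon|I_\alpha| .$$
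Write $t-\varepsilon$ for $(t_1-\varepsilon,\dots,t_d-\varepsilon)$. By (T1), (T4) and induction on $l$,
$$Y_t^l+Z_l\subset Y_{t-\varepsilon}^l\qquad\text{for }t\in(\varepsilon,1]^d.\tag{8}$$

**Comparison.** Let $\eta=kd\varepsilon$ and $t\in(\eta,1]^d$. Consider an initial segment of the schedule with $l$ pivots, $e$ idle pairs, and $n_i$ pairs with first entry $i$. By induction along the schedule,
$$\sum_iL_iE_t^{n_i}\subset Y_{t-e\varepsilon}^l .$$
At a pivot, use (T3) and monotonicity in the threshold. At an idle pair $(i,j)$, use $E_t^j\subset E_t^{j-1}+I_{\beta_j}v_j$ together with (7) and (8).

There are $(k-1)d$ idle pairs. One more application of (7) and (8) therefore gives
$$L(E_t^d)+D^{\sigma+1}B(b)\subset Y_{t-\eta}^d .$$
By Proposition 5, $|Y_{t-\eta}^d|\ge h|E_t^d|$. Integrating and using (6),
$$|L(A)|\ge h\int_{(\eta,1]^d}|E_t^d|\,dt\ge h|A|-O\Big(\Big(\frac1r+\frac1R\Big)|A|\Big).$$
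Since $N\ge|A|^\gamma$, this is the required bound.

### 5.3. Optimality

Let $E$ be compact with positive volume, and define $\lambda$ by $\lambda^d\operatorname{vol}E=n$. The set $X=\mathbb Z^d\cap(\lambda E+[-1,1]^d)$ satisfies $X+[0,1]^d\supset\lambda E$, so $|X|\ge n$. For any $n$-element subset $A\subset X$ and a suitable $C=C(L)$,
$$|L(A)|\le\operatorname{vol}\big(\lambda L(E)+[-C,C]^d\big)=\lambda^d\big(\operatorname{vol}L(E)+o(1)\big),$$
because $L(E)$ is compact. Taking the infimum over $E$ completes the proof of Theorem 1. ∎

### 5.4. Proof of Theorem 3

By (R1), the tight subspaces are exactly the nonzero finite-dimensional $\mathcal O$-invariant $\mathbb Q$-subspaces.

Suppose there are none, and let $|L(A)|\le K|A|$. Take $u,N,\gamma$ from Lemma 7 and fix an integer $s>1/\gamma$. Consider the $\mathbb Q$-span of the vectors $Mu$, where $M$ runs over words of length at most $j$ in the generators of $\mathcal O$. This span strictly increases with $j$, since otherwise it would be tight. So there are words $M_1,\dots,M_s$ of length at most $s$ for which the $M_ju$ are $\mathbb Q$-independent.

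The set $\sum_j\{-N,\dots,N\}M_ju$ is controlled and has at least $|A|^{\gamma s}$ elements. Hence $|A|^{\gamma s}\ll_{L,K}|A|$, so $|A|$ is bounded in terms of $L$ and $K$.

Now let $U$ be a minimal tight subspace. Its $F$-span is $\mathcal O$-invariant, so it is all of $F^d$. Thus $F^d=\sum_{\lambda\in F^\times}\lambda U$ is a sum, and hence a direct sum, of copies of the simple $\mathbb Q\mathcal O$-module $U$. For a finite $A$, a generic rational combination of finitely many of the projections is a module map $F^d\to U$ that is injective on $A$. By (R2), the minimum of $|L(A)|$ is unchanged if we require $A\subset U$.

The maps $L_i:U\to L(U)$ form a rational family $L''$. It is irreducible because $U$ is minimal and spans $F^d$. Let $T''=\sum_iC_i\otimes L_i''$ be invertible, with the $C_i$ integral of size $m$. Whenever $PL''Q$ is integral, $|\det P\det Q|^m|\det T''|$ is a positive integer. Choose $P,Q$ minimising it. Then $L'=PL''Q$ is coprime. Changing bases and clearing denominators do not affect the cardinalities in question. ∎

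## 6. Proof of Theorem 2

Note that $h(PLQ)=|\det P\det Q|\,h(L)$ for invertible $P,Q$. Call a real family *balanced* if
$$\sum_i\sqrt{L_i^{T}L_i}=\sum_i\sqrt{L_iL_i^{T}}=I .$$

**Lemma 9.** *A balanced family has $h(L)\ge1$.*

*Proof.* We use Borell's stochastic method [B]; see also [CM]. Let $(\beta_s)_{0\le s\le1}$ be standard Brownian motion in $\mathbb R^d$. The Boué–Dupuis formula [BD] states that, for bounded Borel $f$,
$$-\log\mathbb Ee^{-f(\beta_1)}=\inf_u\mathbb E\Big[f\Big(\beta_1+\int_0^1u_s\,ds\Big)+\frac12\int_0^1|u_s|^2ds\Big].$$
The infimum is over square-integrable processes $u=u(\beta)$ that are progressively measurable for the Brownian filtration.

Write $L_i=O_iS_i=R_iO_i$, where $O_i$ is orthogonal, $S_i=\sqrt{L_i^TL_i}$ and $R_i=\sqrt{L_iL_i^T}$. For vectors $x_i$, put $z=\sum_iL_ix_i$. Expanding $\sum_i\langle R_i(O_ix_i-z),O_ix_i-z\rangle\ge0$ and using $\sum R_i=I$ gives
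$$\Big|\sum_iL_ix_i\Big|^2\le\sum_i\langle S_ix_i,x_i\rangle.\tag{9}$$

Given a process $u$, put
$$u^i=u(O_i^T\beta),\qquad X_i=O_i^T\beta_1+\int_0^1u_s^i\,ds,\qquad v=\sum_iL_iu^i .$$
Each $u^i$ has the law of $u$, and each $X_i$ has the law of $\beta_1+\int u$. Since $\sum_iL_iO_i^T=I$, we have $\sum_iL_iX_i=\beta_1+\int v$. By (9) and $\sum S_i=I$, we have $\mathbb E\int|v|^2\le\mathbb E\int|u|^2$.

Let $E$ be compact. Put $f=kn\mathbf 1_{E^c}$ and $g=n\mathbf 1_{L(E)^c}$, so that $g(\sum L_ix_i)\le\frac1k\sum f(x_i)$. Use $v$ in the formula for $g$, and then take the infimum over $u$. This gives $\mathbb Ee^{-g(\beta_1)}\ge\mathbb Ee^{-f(\beta_1)}$.

Letting $n\to\infty$ shows that the standard Gaussian measure of $L(E)$ is at least that of $E$. Apply this to $\varepsilon E$, divide by $\varepsilon^d$ and let $\varepsilon\to0$. We obtain $\operatorname{vol}L(E)\ge\operatorname{vol}E$. ∎

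**Part (a).** The AM–GM inequality gives $\|M\|_1\ge d|\det M|^{1/d}$, so $\tau\ge c$.

To prove $h\ge\tau$, we may assume $\tau>0$. Suppose first that the infimum defining $\tau$ is attained, without loss of generality at $P=Q=I$. For symmetric traceless $Z$, the Cauchy–Schwarz inequality for Schatten norms gives
$$\|L_ie^{sZ}\|_1=\|S_i^{1/2}\cdot S_i^{1/2}e^{sZ}\|_1\le\tfrac12\operatorname{tr}\big(S_i(I+e^{2sZ})\big),$$
with equality at $s=0$. The sum of the right sides is therefore minimal at $s=0$. Differentiating gives $\operatorname{tr}(Z\sum_iS_i)=0$ for all such $Z$, so $\sum_iS_i=\tau^{1/d}I$. The same argument applies to the transposes. Thus $\tau^{-1/d}L$ is balanced, and Lemma 9 gives $h\ge\tau$.

In general, form $L^\varepsilon$ by adjoining to $L$ the $d^2$ matrices $\varepsilon e_ae_b^T$. They contribute
$$\varepsilon\Big(\sum_a|Pe_a|\Big)\Big(\sum_b|Q^Te_b|\Big)$$
to the sum of trace norms. By Hadamard's inequality, both bracketed factors are at least $1$ on $SL_d(\mathbb R)$. So the sublevel sets are compact, and the infimum for $L^\varepsilon$ is attained. For compact $E$ it follows that
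$$\operatorname{vol}L^\varepsilon(E)\ge\tau(L^\varepsilon)\operatorname{vol}E\ge\tau(L)\operatorname{vol}E .$$
The set $L^\varepsilon(E)$ lies within distance $O_E(\varepsilon)$ of the compact set $L(E)$. Let $\varepsilon\to0$.

**Part (b).** For $P,Q\in SL_d(\mathbb R)$ we have $\det\sum_iC_i\otimes PL_iQ=\det T\ne0$. So the $PL_iQ$ cannot all be arbitrarily small, and $\tau>0$.

Suppose $\tau=c$. Then some matrix, say $L_1$, is invertible. Along a subsequence of a minimising sequence, each $P_nL_iQ_n$ converges. By the equality case of AM–GM, its limit is $|\det L_i|^{1/d}O_i$ with $O_i$ orthogonal.

Put $M_i=L_1^{-1}L_i$ and $c_i=|\det M_i|^{1/d}$. Then $Q_n^{-1}M_iQ_n\to c_iO_1^TO_i$. Hence every word satisfies
$$|\operatorname{tr}(M_{j_1}\cdots M_{j_s})|\le d\,c_{j_1}\cdots c_{j_s}.\tag{10}$$

The $\mathbb Q$-algebra generated by the $M_i$ contains $I$ and acts irreducibly on $\mathbb Q^d$, so it is simple. The radical of the form $(X,Y)\mapsto\operatorname{tr}XY$ is an ideal not containing $I$. So the form is nondegenerate on the algebra, and hence on its real span.

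Pair against a fixed basis consisting of words. Then (10) shows that $M_i=0$ whenever $c_i=0$, and that the semigroup generated by the remaining $M_i/c_i$ is bounded. Its elements have determinant $\pm1$. Its closure is thus a compact subsemigroup of $GL_d(\mathbb R)$, hence a compact group, hence conjugate into the orthogonal group. So $L$ is conformal.

**Part (c).** The family maps the box $\prod_a[-x_a,x_a]$ into the box with half-sides $(Gx)_a$. So $h(L)\le\prod_a(Gx)_a/x_a$ for every positive $x$.

Irreducibility, applied to coordinate subspaces, shows that every nonempty proper set of $s$ columns of $G$ has nonzero entries in more than $s$ rows. That is, $G$ is fully indecomposable. By the Sinkhorn–Knopp theorem [SK], there are positive diagonal matrices $P,Q$ with $PGQ$ doubly stochastic.

For the family $PLQ$, the two sums in the definition of balance are the diagonal matrices of column sums and row sums of $PGQ$. So $PLQ$ is balanced, and Lemma 9 gives $h(L)\ge1/\det(PQ)$. The choice $x=Q(1,\dots,1)^T$ attains this value. ∎
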